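\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title{Finite and infinite families of spinning liquid ellipsoids\\ for the Euler--Poisson equations}
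\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the free boundary incompressible Euler--Poisson equations which exist for all large times and consist of several \emph{rotating} bodies. Given any hyperbolic solution of the Newtonian $N$-body problem and any spin axes, the centers of mass follow the given orbit and the bodies converge to prescribed Maclaurin spheroids. Every eccentricity outside a discrete set is allowed, unstable ones included. We obtain the same result for secularly stable Jacobi ellipsoids, and we construct solutions with infinitely many spheroids. The convergence takes place at the rate $t^{-2}$, which is optimal because of tidal precession.

\smallskip
\noindent{\it Keywords:}\quad Euler--Poisson equations, free boundary, $N$-body problem, Maclaurin spheroid, Jacobi ellipsoid, inertial waves.

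\smallskip
\noindent{\it 2020 Mathematics Subject Classification:} 35Q35 (35R35, 70F15, 76U05).
\end{abstract}

\section{Introduction}

This paper deals with the Euler--Poisson system for bodies of ideal liquid which occupy disjoint regions $\Omega_j(t)\subset\R^3$ and have constant densities $\rho_j>0$:
\begin{equation}\label{EP}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\rho_j^{-1}\nabla p=-\sum_k\rho_k\int_{\Omega_k(t)}K(x-x')\,dx'&&\text{in }\Omega_j(t),\\
&\dv u=0&&\text{in }\Omega_j(t),\\
&p=0&&\text{on }\partial\Omega_j(t).
\end{aligned}\right.
\end{equation}
Here $K(x)=x/|x|^3$, and the boundaries move with the velocity $u$.

Our aim is to find solutions of \eqref{EP} in which each body spins about its own axis while the centers of mass follow, for all large times, a solution of Newton's equations
\begin{equation}\label{Newton}
\ddot a_j=-\sum_{k\ne j}M_kK(a_{jk}),\qquad a_{jk}:=a_j-a_k .
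\end{equation}

The replacement of \eqref{EP} by \eqref{Newton} is the first step of celestial mechanics. It is hard to justify on an infinite time interval. Each body raises tides on the others, and the resulting oscillations neither disperse nor dissipate. Rotation adds two difficulties. A spinning body is flattened, so it feels a torque and precesses. It also carries vorticity, and hence inertial waves. Their frequencies accumulate on a whole interval, and in general containers they can concentrate on attractors and develop small scales (see \cite{CS,RGV}). We show that these difficulties can be overcome for the classical ellipsoidal figures of equilibrium. The results concern Maclaurin spheroids (Section \ref{ss:mac}), infinite families (Section \ref{ss:inf}) and Jacobi ellipsoids (Section \ref{ss:jac}). The method is described in Section \ref{ss:out}.

\subsection{Maclaurin spheroids}\label{ss:mac}

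For $y\in\R^3$ write $y_\perp=(y_1,y_2,0)$ and $Jy=(-y_2,y_1,0)$. Let
\[
E=\{Q<1\},\qquad Q(y)=\sum_{i=1}^3\frac{y_i^2}{\alpha_i^2},\qquad \alpha_1\ge\alpha_2\ge\alpha_3>0 .
\]
Given $\rho>0$ and $\omega\ge0$, set
\[
W(y)=-\rho\int_E\frac{dy'}{|y-y'|}-\frac{\omega^2}{2}|y_\perp|^2 .
\]
Inside $E$ this is a quadratic polynomial. We call $(E,\rho,\omega)$ a \emph{rotating ellipsoid} if $W$ is constant on $\partial E$. Then $W=\text{const}+\kappa Q$ in $E$ with $\kappa>0$, and the rigid rotation $y\mapsto e^{t\omega J}y$ solves \eqref{EP} with pressure $\rho\kappa(1-Q)$. If $\alpha_1=\alpha_2$ we have a \emph{Maclaurin spheroid}. There is one for every size, density and eccentricity $e=(1-\alpha_3^2/\alpha_1^2)^{1/2}\in[0,1)$, and
\begin{equation}\label{maclaurin}
\frac{\omega^2}{2\pi\rho}=\frac{\sqrt{1-e^2}}{e^3}(3-2e^2)\arcsin e-\frac{3(1-e^2)}{e^2},
\end{equation}
which is positive for $e>0$. If $\alpha_1>\alpha_2$ we have a \emph{Jacobi ellipsoid}, and again $\omega>0$. We refer to \cite{Ch,Ly} for these facts.

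Take rotating ellipsoids $(E_j,\rho_j,\omega_j)$ with masses $M_j=\rho_j|E_j|$, and orientations $R_j^0\in SO(3)$. Put $R_j(t)=R_j^0e^{t\omega_jJ}$. The \emph{spin axis} is $\bn_j=R_j^0(0,0,1)^T$. We look for flow maps of the form
\begin{equation}\label{ansatz}
\eta_j(t,y)=a_j(t)+b_j(t)+R_j(t)\bigl(y+\theta_j(t,y)\bigr),\qquad \int_{E_j}\theta_j\,dy=0 .
\end{equation}
By a \emph{solution} we mean a family of maps $\eta_j$, of class $C^2$ in $t$ with values in $C^\infty(\overline{E_j})$, which are volume preserving embeddings with disjoint images and for which \eqref{EP} holds with $\Omega_j(t)=\eta_j(t,E_j)$ and $u\circ\eta_j=\partial_t\eta_j$. We also require $p>0$ in $\Omega_j(t)$ and the Taylor sign condition $\nabla p\ne0$ on $\partial\Omega_j(t)$.

A solution of \eqref{Newton} with $N$ bodies is \emph{hyperbolic} if the limits $w_j=\lim_{t\to+\infty}a_j(t)/t$ exist and are pairwise distinct. Such solutions exist for all masses and all distinct $w_j$ (see \cite{MV}).

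Let us recall what is known. For the local theory of a free liquid surface under the Taylor sign condition see \cite{Lin}, and \cite{LN} for the estimates with self-gravitation. In two dimensions, Bieri, Miao, Shahshahani and Wu \cite{BMSW} obtained a long lifespan for small perturbations of a single self-gravitating disc. Binaries which rotate as one rigid body go back to Lichtenstein \cite{Lich}; see McCann \cite{Mc} for gases. For compressible fluids, Parmeshwar \cite{Pa} constructed global solutions made of $N$ stars, each of which expands.

The closest work is that of Miao and Shahshahani \cite{MS}. They consider \eqref{EP} for two equal, symmetrically placed, irrotational bodies which start as round balls. They prove that the solution stays regular until the first closest approach and estimate the tidal energy. Their constants do not depend on the initial separation, so the initial time may be sent to $-\infty$. Irrotationality is essential there, since it reduces the problem to the boundary.

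For the gravitational Hartree equation, solitons following two-body orbits were constructed by Krieger, Martel and Rapha\"el \cite{KMR}; see \cite{GSW} and the references therein for more bodies. To our knowledge, the following theorem is the first result of this kind for fluid bodies with spin.

\begin{theorem}[Spinning spheroids on hyperbolic orbits]\label{thm:N}
There is a set $\Sigma\subset(0,1)$, without accumulation point in $[0,1)$, with the following property. Let $E_1,\dots,E_N$ be Maclaurin spheroids of arbitrary sizes and densities whose eccentricities are not in $\Sigma$. Let $R_1^0,\dots,R_N^0\in SO(3)$, and let $(a_j)$ be a hyperbolic solution of \eqref{Newton}. Then there are $T>0$ and a solution \eqref{ansatz} of \eqref{EP} on $[T,\infty)$ such that, for every $m$,
\begin{equation}\label{rate}
|b_j(t)|+\sum_{i=0}^2\|\partial_t^i\theta_j(t)\|_{C^m(\overline{E_j})}\le C_m\,t^{-2},\qquad t\ge T .
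\end{equation}
\end{theorem}

\begin{remark}\label{rem:stable}
Let $\nu$ be the outer normal of $E$. For $h\in L^2(\partial E)$ put
\begin{equation}\label{Qform}
\cQ(h)=\int_{\partial E}|\nabla W|\,h^2\,dS-\rho\iint_{\partial E\times\partial E}\frac{h(y)h(y')}{|y-y'|}\,dS\,dS' .
\end{equation}
Call $h$ \emph{admissible} if $\int_{\partial E}h\,dS=0$ and $\int_{\partial E}yh\,dS=0$. A classical theorem of Lyapunov and Poincar\'e (see \cite{Po,Ly}) states that, for a Maclaurin spheroid with $e<e_*\approx0.8127$, one has $\cQ(h)>0$ for all admissible $h\neq0$. By Lemma \ref{lem:L} below, $\Sigma$ therefore does not meet $[0,e_*)$. Stability is not needed in Theorem \ref{thm:N}, however. Outside $\Sigma$ it also covers the dynamically unstable range $e>0.9529$ (see \cite{Ch}).
\end{remark}

\begin{remark}
Since \eqref{EP} is reversible, we also get solutions on $(-\infty,-T]$ in which spinning bodies arrive from infinity. We prove uniqueness only in a restricted class (Remark \ref{rem:unique}). Parabolic orbits and eccentricities in $\Sigma$ are not treated, and no stability of the solutions is claimed.
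\end{remark}

\subsection{Infinite families}\label{ss:inf}

Theorem \ref{thm:N} follows from a quantitative statement whose constants do not depend on the number of bodies. Let the index $j$ run over a finite or countable set.

\begin{assumption}\label{ass}
The curves $a_j\in C^2([0,\infty);\R^3)$ solve \eqref{Newton} and satisfy:
\begin{itemize}
\item (Convergence) For each $j$, the series $\sum_{k\ne j}|a_{jk}(t)|^{-2}$ converges locally uniformly in $t$.
\item (Separation) There are $d_0>0$ and $0<v\le1$ such that
\[
\sum_{k\ne j}|a_{jk}(t)|^{-3}\le(d_0+vt)^{-3}\qquad\text{for all $j$ and all $t\ge0$.}
\]
\end{itemize}
\end{assumption}

\begin{theorem}[Existence up to time zero]\label{thm:quant}
Fix a finite list of Maclaurin spheroids whose eccentricities are not in $\Sigma$. There are constants $D_0$ and $C_m$, depending only on the list and on $m$, with the following property. Let each $E_j$ belong to the list, let $R_j^0\in SO(3)$, and let Assumption \ref{ass} hold with $d_0v^2\ge D_0$. Then \eqref{EP} has a solution \eqref{ansatz} on $[0,\infty)$ with
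\[
v|b_j(t)|+\sum_{i=0}^2\|\partial_t^i\theta_j(t)\|_{C^m(\overline{E_j})}\le\frac{C_m}{v(d_0+vt)^2}.
\]
\end{theorem}

\begin{corollary}[Infinitely many spheroids]\label{cor:inf}
Let $(E_j)_{j\ge1}$ be taken from such a list, let $R_j^0\in SO(3)$, and let $w_j\in\R^3$ satisfy $\sup_j\sum_{k\ne j}|w_j-w_k|^{-2}<\infty$. For all large $T$, \eqref{Newton} has a solution with $a_j(0)=Tw_j$ and $\dot a_j(0)=w_j$ to which Theorem \ref{thm:quant} applies.
\end{corollary}

For instance, one may take $w_j=(j,0,0)$.

\begin{remark}
The distances in Assumption \ref{ass} need not increase. Suppose that $N$ bodies satisfy $|a_{jk}(t)|\ge cN^{1/3}(L+|t|)$ on $\R$, with $0<c\le1$ fixed and $L$ large. Take $d_0=cL/2$ and $v=(D_0/d_0)^{1/2}$, and move the origin of time to $-d_0/v$. Theorem \ref{thm:quant} then gives a solution which starts a time of order $L^{3/2}$ before the encounter and passes through it.
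\end{remark}

\subsection{Jacobi ellipsoids and precession}\label{ss:jac}

A Jacobi ellipsoid is not axisymmetric. Its field oscillates in time, and its phase of rotation is a neutral direction along which perturbations can drift. It is called \emph{secularly stable} if
\begin{equation}\label{secular}
\cQ(h)+\frac{\omega^2}{\int_E|y_\perp|^2dy}\Bigl(\int_{\partial E}|y_\perp|^2h\,dS\Bigr)^2>0
\end{equation}
for every admissible $h$ which is not a multiple of $Jy\cdot\nu$. The left side is, up to the factor $\rho$, the second variation of the energy at fixed angular momentum. By the work of Lyapunov and Poincar\'e, \eqref{secular} holds between the bifurcation from the Maclaurin spheroids and the pear-shaped bifurcation at $\alpha_2/\alpha_1\approx0.432$ (see \cite{Po,Ly,Ch}).

\begin{theorem}[Jacobi ellipsoids]\label{thm:J}
Theorem \ref{thm:N} remains true if some or all of the $E_j$ are secularly stable Jacobi ellipsoids.
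\end{theorem}

Our last result identifies the leading correction to the spins.

\begin{proposition}[Tidal precession]\label{prop:prec}
For the solutions of Theorems \ref{thm:N} and \ref{thm:J}, let $S_j(t)$ be the angular momentum of the $j$-th body about its center of mass. Let $\alpha_i$ be the semi-axes of $E_j$, and put $w_{jk}=w_j-w_k$ and $\beta_j=\frac{M_j}{10}(\alpha_1^2+\alpha_2^2-2\alpha_3^2)$. Then
\[
S_j(t)=\frac{M_j}5(\alpha_1^2+\alpha_2^2)\,\omega_j\bn_j+\frac{3\beta_j}{2t^2}\sum_{k\ne j}M_k\frac{(\bn_j\cdot w_{jk})\,\bn_j\times w_{jk}}{|w_{jk}|^5}+o(t^{-2}).
\]
If the coefficient of $t^{-2}$ is nonzero, the rate in \eqref{rate} cannot be improved.
\end{proposition}

\subsection{Outline of the proofs}\label{ss:out}

We solve for $(\theta_j,b_j)$ by a contraction, integrating from $t=+\infty$. For the semilinear Schr\"odinger equation, such a scheme was applied to finite and infinite families of solitons in \cite{LLT}. Here the equation is quasilinear and the tidal force decays only like $t^{-3}$. Three ingredients deal with this.

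First, on an ellipsoid the linearized operator does not raise the degree of polynomials. This goes back to Poincar\'e \cite{Po}, Bryan \cite{Br} and Cartan \cite{Ca}; see also \cite{Le,BR,CV}. We measure regularity by the decay of orthogonal polynomial expansions. Inertial waves then cause no loss of regularity, and we need no information on their frequencies.

Second, the usual energy controls $\partial_t\theta$ but not $\theta$, and integrating it would cost one power of $t$ too many. We use Weber's transformation, which amounts to working with displacements that preserve circulation (compare \cite{FS}). It yields a first order system with a second conserved quantity, and this one controls $\theta$.

Third, the nonlinear terms lose one derivative, with coefficients that are integrable in time. We recover it by letting the radius of analyticity vary, as in the Cauchy--Kovalevskaya approach to water waves \cite{KN}.

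These steps are carried out in Section \ref{sec:fix} for abstract tidal forces. In Section \ref{sec:sph} we check the hypotheses and prove Theorems \ref{thm:N} and \ref{thm:quant} and Corollary \ref{cor:inf}. Theorem \ref{thm:J} is proved in Section \ref{sec:jac} and Proposition \ref{prop:prec} in Section \ref{sec:prec}.

\section{The fixed point argument}\label{sec:fix}

\subsubsection*{Notation and preliminary lemmas}

Fix a rotating ellipsoid $(E,\rho,\omega)$. Constants implied by $\lesssim$ may depend on it. The scalar product and norm of $L^2(E)$ are $\ip\cdot\cdot$ and $\|\cdot\|$. The Jacobian matrix of $\theta$ is $D\theta$, and we always write $\xi=y+\theta$.

Let $\cP_n$ be the space of polynomials of degree at most $n$ which are orthogonal in $L^2(E)$ to all polynomials of degree less than $n$. The orthogonal projection $\Pi_n$ onto $\cP_n$ acts on vectors and matrices componentwise. Let $\Delta_D^{-1}$ be the inverse of the Dirichlet Laplacian. In $L^2(E;\R^3)$, let $\cS$ be the subspace of divergence free fields and $\cH\subset\cS$ that of gradients of harmonic functions. The orthogonal projection onto $\cS$ is
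\[
\PP=I-\nabla\Delta_D^{-1}\dv ,
\]
and it maps gradients into $\cH$. We write $\HH$ for the orthogonal projection onto $\cH$, and $\PP_*=\PP(I-\Pi_0)$.

The facts in the next lemma are classical (see \cite{DX,KL,BR}). We include the short proofs.

\begin{lemma}[Polynomials on an ellipsoid]\label{lem:poly}\leavevmode
\begin{enumerate}[(i)]
\item For $f\in\cP_n$ and $g\in H^1(E)$,
\[
\|f\|_{L^2(\partial E)}\lesssim(n+1)^{\frac12}\|f\|,\quad \|f\|_{C^m}\lesssim_m(n+1)^{2m+3}\|f\|,\quad n\|\Pi_ng\|\lesssim\|\nabla g\| .
\]
\item The operator $\Delta_D^{-1}$ maps polynomials to polynomials and raises the degree by at most two. The projections $\PP$ and $\HH$ commute with every $\Pi_n$.
\item Let $k$ be odd, homogeneous of degree $-2$ and smooth away from $0$. Let $\phi(y,x)$ be a polynomial of degree at most $n$. Then $\int_Ek(y'-y)\phi(y,y'-y)\,dy'$ is a polynomial in $y\in E$ of degree at most $n+1$.
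\end{enumerate}
\end{lemma}

\begin{proof}
(i) The polynomial $y\cdot\nabla f-nf$ has degree less than $n$. Hence
\[
\int_{\partial E}f^2\,y\cdot\nu\,dS=\int_E\dv(yf^2)\,dy=(2n+3)\|f\|^2,
\]
which gives the first bound. By Markov's inequality $\|\nabla f\|_\infty\lesssim n^2\|f\|_\infty$, we have $|f|\ge\frac12\|f\|_\infty$ on a set of measure $\gtrsim(n+1)^{-6}$. This gives the second bound for $m=0$, and Markov's inequality gives the rest. For the third, a linear change of variables reduces us to the unit ball. There the operator $-\dv(\nabla-y\,y\cdot\nabla)$ is symmetric and does not raise the degree. Its action on leading terms shows that it equals $n(n+3)$ on $\cP_n$. Its quadratic form $\int(|\nabla g|^2-|y\cdot\nabla g|^2)$ lies between $0$ and $\|\nabla g\|^2$. So $n(n+3)\|\Pi_ng\|^2\le\|\nabla g\|^2$.

(ii) The map $\phi\mapsto\Delta((1-Q)\phi)$ sends the polynomials of degree at most $n$ into themselves. It is injective by the maximum principle, hence bijective. This proves the first claim, and shows that $\PP$ does not raise the degree.

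Let $V$ be the space of restrictions to $\partial E$ of polynomials of degree at most $n+1$. By the first claim, each element of $V$ has a harmonic polynomial extension $\varphi$ of degree at most $n+1$. The map $\varphi|_{\partial E}\mapsto\nabla Q\cdot\nabla\varphi|_{\partial E}$ acts on $V$, and its kernel consists of the constants. Its range is therefore the whole hyperplane $\{\psi\in V:\int_{\partial E}\psi|\nabla Q|^{-1}dS=0\}$. If $\zeta\in\cS$ is a polynomial of degree at most $n$, then $\nabla Q\cdot\zeta$ lies in this hyperplane. So $\zeta\cdot\nu=\partial_\nu\varphi$ for such a $\varphi$, and $\HH\zeta=\nabla\varphi$. Thus $\HH=\HH\PP$ does not raise the degree either. Being self-adjoint, $\PP$ and $\HH$ commute with $\Pi_n$.

(iii) For $\vartheta\in S^2$ let $r_-<0<r_+$ be the roots of $Q(y+r\vartheta)=1$. Use polar coordinates centered at $y$ and average over $\pm\vartheta$. Since $k$ is odd, the integral equals
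\begin{equation}\label{polar}
\frac12\int_{S^2}k(\vartheta)\Bigl(\int_0^{r_+}+\int_0^{r_-}\Bigr)\phi(y,r\vartheta)\,dr\,d\vartheta .
\end{equation}
Now $r_++r_-$ is linear in $y$ and $r_+r_-=(Q(y)-1)/Q(\vartheta)$ is quadratic. Hence $r_+^l+r_-^l$ is a polynomial in $y$ of degree at most $l$.
\end{proof}

For $s\ge0$ and $\sigma\in[1,2]$, let $X^s$ be the Banach space with norm
\[
|f|_s=\sup_{n\ge0}\,(n+1)^se^{\sigma n}\|\Pi_nf\| .
\]
All constants below are uniform in $\sigma$. By Lemma \ref{lem:poly}, $\|f\|_{C^m}\lesssim_m|f|_0$, and $\PP$ is bounded on $X^s$.

\begin{lemma}\label{lem:X}
The maps $\nabla:X^{s+1}\to X^s$ and $\nabla\Delta_D^{-1}:X^s\to X^{s+1}$ are bounded. Next, let $s\ge5$ and let $\mathcal M$ be an $m$-linear map. Assume that for $f_i\in\cP_{n_i}$ its value is a polynomial of degree at most $n_1+\dots+n_m+1$, and that
\[
\|\mathcal M(f_1,\dots,f_m)\|\le A\|f_i\|\prod_{l\ne i}\|f_l\|_\infty\qquad\text{for each }i .
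\]
Then $|\mathcal M(f_1,\dots,f_m)|_s\le AC_s^m\prod_i|f_i|_s$. In particular $X^s$ is an algebra for $s\ge5$.
\end{lemma}

\begin{proof}
Let $f\in\cP_n$. For $g\in\cP_l$ with $l<n$,
\[
|\ip{\partial_if}{g}|=\Bigl|\int_{\partial E}fg\,\nu_i\,dS\Bigr|\lesssim(n+1)\|f\|\|g\|,
\]
while $\Pi_l\partial_if=0$ for $l\ge n$. Also $\varphi=\Delta_D^{-1}f$ satisfies
\[
\|\nabla\varphi\|^2=-\ip f{\Pi_n\varphi}\lesssim(n+1)^{-1}\|f\|\|\nabla\varphi\|,
\]
and $\nabla\varphi$ has degree at most $n+1$. The first two claims follow by summing geometric series, as $\sigma\ge1$.

For the last claim assume $|f_i|_s=1$ and expand each $f_i$. Consider the terms with $n_1+\dots+n_m=p$. Put a factor of largest degree in $L^2$; it has $n_i+1\ge(p+1)/m$. Put the others in $L^\infty$ and use Lemma \ref{lem:poly}(i). The $L^2$ norms of these terms add up to at most
\[
A\,m^{s+1}(p+1)^{-s}e^{-\sigma p}\Bigl(C\sum_{n\ge0}(n+1)^{3-s}\Bigr)^{m-1}.
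\]
Only $p\ge n-1$ contributes to $\Pi_n\mathcal M$, and we sum over such $p$.
\end{proof}

We turn to the self-attraction of a deformed body. For $\theta$ small in $C^1$ define
\[
G(\theta)(y)=\int_EK\bigl(\xi(y)-\xi(y')\bigr)dy',\qquad W_\theta(y)=-\rho\int_E\frac{dy'}{|\xi(y)-\xi(y')|}-\frac{\omega^2}2|\xi_\perp(y)|^2 ,
\]
so that
\begin{equation}\label{gradW}
\nabla W_\theta=(D\xi)^T\bigl(\rho\,G(\theta)-\omega^2\xi_\perp\bigr).
\end{equation}
Since $K$ is analytic and homogeneous,
\begin{equation}\label{DK}
|D^mK(x)|\le m!\,C^{m+1}|x|^{-m-2},
\end{equation}
and its Taylor series at $x$ converges to it in a ball of radius $c|x|$.

\begin{lemma}\label{lem:grav}
For $|\theta|_7$ small we have $\nabla W_\theta=\nabla W+\cN_1\theta+\cN_2(\theta)$, where all terms are gradients. The linear map $\cN_1:X^7\to X^6$ is bounded and does not raise the degree of polynomials. Moreover $\cN_2(0)=0$ and
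\[
|\cN_2(\theta)-\cN_2(\theta')|_6\lesssim(|\theta|_7+|\theta'|_7)\,|\theta-\theta'|_7 .
\]
\end{lemma}

\begin{proof}
Put $x=y-y'$, and $\bar A=\int_0^1A(y-rx)\,dr$ for a matrix field $A$. Then $\xi(y)-\xi(y')=x+\overline{D\theta}\,x$. Hence $G(\theta)=\sum_{m\ge0}G_m(D\theta,\dots,D\theta)$, where
\[
G_m(A_1,\dots,A_m)(y)=\frac1{m!}\int_ED^mK(x)[\bar A_1x,\dots,\bar A_mx]\,dy' .
\]
The kernels $x^{\gamma'}\partial^\gamma K(x)$ with $|\gamma|=|\gamma'|=m$ are odd and homogeneous of degree $-2$. So Lemma \ref{lem:poly}(iii) gives the degree condition of Lemma \ref{lem:X}. Extending $A_i$ by zero and using \eqref{DK},
\[
|G_m(A_1,\dots,A_m)(y)|\le C^{m+1}\prod_{l\ne i}\|A_l\|_\infty\int_{|x|\le2\alpha_1}\int_0^1\frac{|A_i(y-rx)|}{|x|^2}\,dr\,dx .
\]
Minkowski's inequality gives the required $L^2$ bound. Thus $G_m$ has norm at most $C^{m+1}$ on $X^6$. By \eqref{gradW}, $\theta\mapsto\nabla W_\theta$ is a convergent power series from a ball of $X^7$ to $X^6$. Its linear term is
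\begin{equation}\label{N1}
\cN_1\theta=(D\theta)^T\nabla W+\rho\,G_1(D\theta)-\omega^2\theta_\perp=\nabla\,\partial_\lambda W_{\lambda\theta}\big|_{\lambda=0}.
\end{equation}
All claims follow.
\end{proof}

\subsubsection*{The linearized system}

Put $\cS_n=\Pi_n\cS$ and $\cH_n=\Pi_n\cH$. On divergence free fields define
\[
\cC=2\omega\,\PP J,\qquad \cL=\PP\cN_1 .
\]
The Coriolis operator $\cC$ is bounded, skew-symmetric, and preserves each $\cS_n$.

\begin{lemma}\label{lem:L}
The operator $\cL$ is symmetric on $\cS_n$ and maps it into $\cH_n$. We have $\ip{\cL\zeta}{\zeta}=\cQ(\zeta\cdot\nu)$, and for some $c>0$,
\begin{equation}\label{Lbounds}
\|\cL\zeta\|\lesssim(n+1)\|\zeta\|\ \text{ on }\cS_n,\qquad \ip{\cL z}{z}\ge(cn-4\pi\rho)\|z\|^2\ \text{ on }\cH_n .
\end{equation}
If $\cL$ is positive definite on $\cH_n$, then the operator
\[
\cA_n(\zeta,z)=(-\cC\zeta+z,\,-\cL\zeta)\qquad\text{on }\cS_n\times\cH_n
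\]
is skew-symmetric for the norm whose square is $\|\zeta\|^2+\ip{\cL^{-1}z}{z}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a divergence free polynomial field and $h=\zeta\cdot\nu$. Since $K(y-y')=\nabla_{y'}|y-y'|^{-1}$,
\[
\partial_\lambda W_{\lambda\zeta}\big|_{\lambda=0}=\zeta\cdot\nabla W-\rho\,\phi,\qquad \phi(y)=\int_{\partial E}\frac{h(y')}{|y-y'|}\,dS' .
\]
On $\partial E$ we have $\nabla W=|\nabla W|\nu$. The divergence theorem now shows that $\ip{\cL\zeta}{\zeta'}$ is the symmetric bilinear form associated with \eqref{Qform}. As $\cL$ does not raise the degree and takes values in $\cH$, it maps $\cS_n$ into $\cH_n$. In particular $\cL=\HH\cL\HH$.

We have $\frac1{4\pi}\int_{\R^3}|\nabla\phi|^2=\int_{\partial E}\phi h\,dS=\ip{\nabla\phi}{\zeta}$. So the double integral in \eqref{Qform} lies between $0$ and $4\pi\|\zeta\|^2$. With Lemma \ref{lem:poly}(i) this gives the first bound in \eqref{Lbounds}. Now let $z=\nabla\varphi\in\cH_n$ and $h=z\cdot\nu$. For a polynomial $\psi$ of degree at most $n$ we have $\int_{\partial E}\psi h\,dS=\ip{\nabla\psi}{z}=0$. Therefore
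\[
\|z\|^2=\int_{\partial E}\varphi h\,dS=\int_{\partial E}(\Pi_{n+1}\varphi)\,h\,dS\lesssim(n+1)^{-\frac12}\|z\|\,\|h\|_{L^2(\partial E)} .
\]
Since $|\nabla W|$ is bounded below on $\partial E$, the second bound follows. The last claim is the identity $\ip{-\cC\zeta+z}{\zeta}-\ip{\cL^{-1}z}{\cL\zeta}=0$.
\end{proof}

We call the ellipsoid \emph{nondegenerate} if, for every $n\ge1$, the eigenvalues of $\cA_n$ on the imaginary axis are semisimple. Fix $n_0\ge1$ such that $\cL\ge1$ on $\cH_n$ for $n\ge n_0$. By Lemma \ref{lem:L}, nondegeneracy is a condition on the finitely many matrices $\cA_n$ with $n<n_0$.

Let $0<v\le1$ and $d_0v^2\ge1$. For $t\ge0$ set
\[
d=d_0+vt,\qquad \eps=\frac1{vd^2},\qquad \delta=\frac1{d_0v^2},\qquad \sigma=2-\frac{d_0}{d}.
\]
Then
\begin{equation}\label{weights}
d^{-3}\le\eps\le\delta,\qquad \eps^2\le\delta d^{-3},\qquad \int_t^\infty d^{-3}\,ds=\frac{\eps(t)}2,\qquad \eps=\delta\,\dot\sigma .
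\end{equation}
From now on, norms $|\cdot|_s$ at time $t$ are taken with $\sigma=\sigma(t)$. For a field $\theta$ such that every $\Pi_n\theta$ is $C^2$ in time, put
\[
[\theta]=\sup_{t\ge0}\ \eps^{-1}\bigl(|\theta|_7+|\theta_t|_7+|\theta_{tt}|_6\bigr).
\]
If this is finite, then $\theta$ is $C^2$ in time with values in $C^\infty(\overline E)$.

\begin{lemma}[Linear estimate]\label{lem:lin}
Let $E$ be nondegenerate. Let $f_0,f_2\in C([0,\infty);\cH)$ and $f_1\in C^1([0,\infty);\cS)$ have zero mean and satisfy
\[
|f_0|_7\le A_0d^{-3},\qquad |f_1|_6+|\partial_tf_1|_6+|f_2|_6\le A_1\eps^2 .
\]
Then the equation
\begin{equation}\label{second}
\zeta_{tt}+\cC\zeta_t+\cL\zeta=f:=f_0+\partial_tf_1+f_2
\end{equation}
has a divergence free solution of zero mean, depending linearly on $(f_0,f_1,f_2)$, with $[\zeta]\lesssim A_0+\delta A_1$. The constant is independent of $d_0$ and $v$.
\end{lemma}

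\begin{proof}
We work in each block $n\ge1$ and omit $\Pi_n$ from the notation. We solve
\begin{equation}\label{first}
\partial_t(\zeta,z)=\cA_n(\zeta,z)+(f_1,\,f_0+f_2)\qquad\text{in }\cS_n\times\cH_n ,
\end{equation}
which implies \eqref{second}. Put $A=A_0+\delta A_1$.

Let $n\ge n_0$. Integrate \eqref{first} from $+\infty$. By Lemma \ref{lem:L} and $\cL\ge1$ on $\cH_n$,
\[
\|\zeta(t)\|\le\int_t^\infty\bigl(\|f_0\|+\|f_1\|+\|f_2\|\bigr)ds .
\]
Moreover $\zeta$, $z$ and $\zeta_t$ tend to $0$. The energy $\|\zeta_t\|^2+\ip{\cL\zeta}{\zeta}$ is at least $\|\zeta_t\|^2$, and its derivative is $2\ip f{\zeta_t}$. Hence $\|\zeta_t(t)\|\le\int_t^\infty\|f\|\,ds$. Since $\sigma$ increases, \eqref{weights} gives
\begin{align*}
\int_t^\infty d^{-3}e^{-n\sigma}ds&\le\eps(t)e^{-n\sigma(t)},\\
\int_t^\infty(n+1)\eps^2e^{-n\sigma}ds&\le\delta\eps(t)\int_t^\infty(n+1)\dot\sigma e^{-n\sigma}ds\le2\delta\eps(t)e^{-n\sigma(t)} .
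\end{align*}
The second line recovers the missing power of $n$. We obtain
\[
\|\zeta\|+\|\zeta_t\|\lesssim A\,\eps\,(n+1)^{-7}e^{-n\sigma}.
\]

Let $n<n_0$. The source in \eqref{first} is $O(Ad^{-3})$. On the spectral subspace of $\cA_n$ where $\operatorname{Re}\lambda\ge0$, the group $e^{t\cA_n}$ is bounded for $t\le0$, by nondegeneracy. There we integrate from $+\infty$ and get $O(A\eps)$. On the subspace where $\operatorname{Re}\lambda<0$ we integrate from $0$. Since $d(t)\le(1+t-s)d(s)$ for $s\le t$, the result is $O(Ad^{-3})$. Thus $\zeta$, $z$, and by \eqref{first} also $\zeta_t$, are $O(A\eps)$.

Finally, $|\zeta_{tt}|_6\lesssim A\eps$ follows from \eqref{second}, \eqref{Lbounds} and \eqref{weights}.
\end{proof}

\subsubsection*{The nonlinear system}

We now consider a finite or countable family of ellipsoids $E_j$ taken from a finite list. A \emph{configuration} at time $t$ is a family $U=(\theta_j,b_j)$ such that each $\theta_j$ has zero mean, $|\theta|_7:=\sup_j|\theta_j|_7\le1$ and $|b|:=\sup_j|b_j|\le1$. For time-dependent families, with $b_j$ continuous, we use the complete norm
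\[
\|U\|_*=\sup_j\Bigl([\theta_j]+\sup_{t\ge0}v^2d^2|b_j|\Bigr).
\]

Suppose that vector fields $\tau_j(t,U)$ on $E_j$ and vectors $g_j(t,U)$ are given for every configuration. We assume that $\tau_j$ has zero mean, that $(D\xi_j)^T\tau_j$ is a gradient, and that $\tau_j$ and $g_j$ are continuous in $t$ (in $L^2$ and $\R^3$) along paths of configurations with $\|U\|_*<\infty$. We also assume
\begin{equation}\label{hyp}
\begin{aligned}
&|\tau_j(t,0)|_7\le C_1d^{-3},&\ &|\tau_j(t,U)-\tau_j(t,U')|_7\le C_1\bigl(d^{-3}|\theta-\theta'|_7+d^{-4}|b-b'|\bigr),\\
&|g_j(t,0)|\le C_1d^{-4},&&|g_j(t,U)-g_j(t,U')|\le C_1\bigl(d^{-4}|\theta-\theta'|_7+d^{-3}|b-b'|\bigr).
\end{aligned}
\end{equation}
Dropping the index $j$, set
\[
\cE=\theta_{tt}+2\omega J\theta_t-\omega^2\xi_\perp+\rho\,G(\theta)+\tau(t,U).
\]
The system to be solved for each body is
\begin{equation}\label{system}
(D\xi)^T\cE+\nabla P=0,\qquad P|_{\partial E}=0,\qquad \det D\xi=1,\qquad \ddot b=g(t,U).
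\end{equation}

\begin{proposition}\label{prop:main}
Assume \eqref{hyp}, and let all ellipsoids of the list be nondegenerate. There are $\Lambda$ and $\delta_0>0$, depending only on the list and on $C_1$, such that for $\delta\le\delta_0$ the system \eqref{system} has a solution on $[0,\infty)$ with $\|U\|_*\le\Lambda$. It satisfies $\|D\theta_j\|_\infty\le\frac12$ and $P_j\ge\frac12\kappa_j(1-Q_j)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reformulation.} Let $q(A)=1+\operatorname{tr}A-\det(I+A)$, a polynomial which vanishes to second order at $0$. Put
\[
\chi=\nabla\Delta_D^{-1}q(D\theta).
\]
This field has zero mean and $\PP\chi=0$. The constraint $\det D\xi=1$ says exactly that $\zeta=\theta-\chi$ is divergence free. Next, direct differentiation gives Weber's identity
\begin{gather*}
(D\theta)^T(\theta_{tt}+2\omega J\theta_t)=\partial_tY-\nabla B,\\
Y=(D\theta)^T(\theta_t+\omega J\theta),\qquad B=\tfrac12|\theta_t|^2+\omega\,\theta_t\cdot J\theta .
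\end{gather*}
With \eqref{gradW} and Lemma \ref{lem:grav}, we get
\begin{equation}\label{expand}
(D\xi)^T\cE=\theta_{tt}+2\omega J\theta_t+\partial_tY-\nabla B+\nabla W+\cN_1\theta+\cN_2(\theta)+(D\xi)^T\tau .
\end{equation}
Since $W$ is constant on $\partial E$, we have $\PP\nabla W=0$. So, when $\zeta=\theta-\chi$ is divergence free, the equation $\PP_*[(D\xi)^T\cE]=0$ is the same as \eqref{second} with
\begin{equation}\label{sources}
\begin{aligned}
f_0&=-\PP_*\tau(t,0),\qquad\qquad f_1=-\PP_*(Y+2\omega J\chi),\\
f_2&=\PP_*\bigl(\nabla B-\cN_1\chi-\cN_2(\theta)-(D\xi)^T\tau(t,U)+\tau(t,0)\bigr).
\end{aligned}
\end{equation}
In $f_0$ and $f_2$ the projection acts on gradients, so these two sources take values in $\cH$.

\emph{Step 2: contraction.} Given $U$, compute $\chi$ and \eqref{sources}, and let $\zeta$ be the solution provided by Lemma \ref{lem:lin}. Define, for each body,
\[
\Gamma(U)=\Bigl(\zeta+\chi,\ \int_t^\infty(s-t)\,g(s,U(s))\,ds\Bigr).
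\]
We have $\int_t^\infty(s-t)d^{-4}ds=(6v^2d^2)^{-1}$. Hence Lemma \ref{lem:lin} and \eqref{hyp} give $\|\Gamma(0)\|_*\le\Lambda/2$ for some $\Lambda$ depending only on the list and on $C_1$.

Let $\|U\|_*,\|U'\|_*\le\Lambda$. Then $|\theta|_7$ and $|b|$ are at most $\Lambda\delta$, so everything is defined if $\delta$ is small. Denote by $\Delta$ the difference between the values of a quantity at $U$ and at $U'$. The fields $D\theta$, $D\theta_t$, $\theta_{tt}$ are $O(\eps)$ in $X^6$, and $D\theta_{tt}$ is $O(\eps)$ in $X^5$. Since $q$, $Y$ and $B$ are at least quadratic, Lemma \ref{lem:X} gives
\begin{align*}
|\Delta\chi|_7+|\Delta\chi_t|_7+|\Delta\chi_{tt}|_6&\le C_\Lambda\eps^2\|U-U'\|_*,\\
|\Delta Y|_6+|\Delta Y_t|_6+|\Delta B|_7&\le C_\Lambda\eps^2\|U-U'\|_* .
\end{align*}
The term $(D\xi)^T\tau$ obeys the same bound in $X^6$, because $d^{-3}\eps\le\eps^2$ and $d^{-4}(v^2d^2)^{-1}\le\eps^2$. Using also Lemma \ref{lem:grav}, we find
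\[
|\Delta f_1|_6+|\partial_t\Delta f_1|_6+|\Delta f_2|_6\le C_\Lambda\eps^2\|U-U'\|_* ,\qquad \Delta f_0=0 .
\]
By \eqref{hyp}, $|\Delta g|\le2C_1\delta d^{-4}\|U-U'\|_*$. Lemma \ref{lem:lin} and $\eps\le\delta$ now yield
\[
\|\Gamma(U)-\Gamma(U')\|_*\le C_\Lambda\delta\,\|U-U'\|_* .
\]
For small $\delta$, the map $\Gamma$ is thus a contraction of the ball of radius $\Lambda$. Let $U$ be its fixed point.

\emph{Step 3: the mean value.} By Step 1 we have $\det D\xi=1$, $\ddot b=g$ and $\PP_*[(D\xi)^T\cE]=0$. The last relation means that
\begin{equation}\label{multiplier}
(D\xi)^T\cE+\nabla P=\lambda(t)\in\R^3,\qquad P=-\Delta_D^{-1}\dv\bigl[(D\xi)^T\cE\bigr].
\end{equation}
For small $\delta$ we have $\|D\theta\|_\infty\le\frac12$, so $\xi$ is an embedding of the convex set $\overline E$. If $Z$ is a smooth divergence free field on $\R^3$, a change of variables gives
\begin{equation}\label{pressure}
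\ip{(D\xi)^{-T}\nabla P}{Z\circ\xi}=\int_{\xi(E)}\nabla(P\circ\xi^{-1})\cdot Z\,dx=0 .
\end{equation}
Moreover $\int_E\cE\,dy=0$, because $\theta$, $\xi$ and $\tau$ have zero mean and $K$ is odd. Multiply \eqref{multiplier} by $(D\xi)^{-T}$ and integrate. We get $\bigl(\int_E(D\xi)^{-T}dy\bigr)\lambda=0$. This matrix is close to $|E|I$, so $\lambda=0$.

Finally, \eqref{expand} shows that $|(D\xi)^T\cE-\nabla W|_6\le C_\Lambda\eps$. Hence $P-\kappa(1-Q)$ vanishes on $\partial E$ and has gradient $O(\delta)$ in $L^\infty$. This gives the lower bound on $P$.
\end{proof}

\begin{remark}\label{rem:unique}
Suppose in addition that $\cL\ge0$ on every $\cS_n$ with $n\ge1$, as is the case for spheroids with $e<e_*$. Then \eqref{system} has only one solution with $\|U\|_*\le\Lambda$. Indeed, for such a solution $\PP\theta$ solves \eqref{second}. Its difference with the solution of Lemma \ref{lem:lin} has zero energy in each block, so it is constant in time, hence zero. Since $b\to0$, it follows that $U=\Gamma(U)$.
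\end{remark}

\section{Finite and infinite families of spheroids}\label{sec:sph}

Two hypotheses of Proposition \ref{prop:main} remain to be checked. We begin with nondegeneracy.

\begin{lemma}\label{lem:generic}
The set $\Sigma$ of eccentricities of degenerate Maclaurin spheroids does not contain $0$ and has no accumulation point in $[0,1)$.
\end{lemma}

\begin{proof}
By scaling we may take $\alpha_1=\rho=1$. Let $M=\operatorname{diag}(1,1,\sqrt{1-e^2})$. The substitution $\zeta(y)=M\zeta'(M^{-1}y)$ identifies $\cS_n$ with the corresponding space for the unit ball. On this fixed space, $\PP J$, $\HH$ and $\cL$ are matrices which are analytic in $e\in[0,1)$. Indeed, the proof of Lemma \ref{lem:poly}(ii) obtains $\PP$ and $\HH$ by solving uniquely solvable linear systems with analytic coefficients, and $\cN_1$ is given by \eqref{N1}, \eqref{polar} and \eqref{maclaurin}. Also $\omega$ is analytic on $(0,1)$. The constant $c$ in \eqref{Lbounds} is locally uniform in $e$. So on each interval $[0,e_1]$ with $e_1<1$ only finitely many $n$ matter, and we may fix $n\ge1$.

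For $e=0$ the space $\cH_n$ consists of the gradients of homogeneous harmonic polynomials of degree $l=n+1\ge2$. On the sphere, $|\nabla W|=4\pi/3$, and the single layer operator equals $4\pi/(2l+1)$ on spherical harmonics of degree $l$. Hence $\cL$ is positive definite on $\cH_n$. This persists for small $e$, and then $\cA_n$ is diagonalizable by Lemma \ref{lem:L}.

Consider the matrix $\mathcal B(e):(\zeta,z)\mapsto(-\cC\zeta+\HH z,-\cL\zeta)$ on $\cS_n\times\cS_n$. It is the direct sum of $\cA_n$ and a zero matrix, and it is analytic on $(0,1)$. Let $\mu(e,\cdot)$ be the monic squarefree part of its characteristic polynomial over the field of meromorphic functions on $(0,1)$. Outside a set without accumulation point in $(0,1)$, the polynomial $\mu(e,\cdot)$ is defined, its roots are simple, and they are the eigenvalues of $\mathcal B(e)$. For small $e$ outside this set we have $\mu(e,\mathcal B(e))=0$. By analytic continuation this holds identically. So $\mathcal B(e)$, and with it $\cA_n$, is diagonalizable outside that set.
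\end{proof}

Next we estimate the interaction. With $\eta_j$ as in \eqref{ansatz}, let
\[
F_j(y)=\sum_{k\ne j}\rho_k\int_{E_k}K\bigl(\eta_j(y)-\eta_k(y')\bigr)dy',\qquad \bar F_j=\frac1{|E_j|}\int_{E_j}F_j\,dy,
\]
and define
\begin{equation}\label{taug}
\tau_j=R_j^T(F_j-\bar F_j),\qquad g_j=-\bar F_j-\ddot a_j,\qquad \mathcal T_j=\sum_{k\ne j}M_k\,DK(a_{jk}).
\end{equation}
The tidal matrix $\mathcal T_j$ is symmetric.

\begin{lemma}\label{lem:tide}
Let the $E_j$ be rotating ellipsoids from a finite list, and let Assumption \ref{ass} hold with $d_0$ large. Then $\tau_j$ and $g_j$ satisfy all the conditions stated before Proposition \ref{prop:main}, with $C_1$ depending only on the list. Moreover
\begin{equation}\label{leading}
|\tau_j(t,0)-R_j^T\mathcal T_jR_j\,y|_7\lesssim d^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Put $x_{jk}=a_{jk}+b_j-b_k$. Taylor's formula gives $F_j=\sum_{k\ne j}\sum_{m\ge0}F_{jk}^m$ with
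\[
F^m_{jk}=\frac{\rho_k}{m!}\int_{E_k}D^mK(x_{jk})\bigl[(R_j\xi_j-R_k\xi_k(y'))^{\otimes m}\bigr]dy' .
\]
For fixed $y'$, the field $R_j\xi_j-R_k\xi_k(y')$ is bounded in the algebra $X^7$ over $E_j$, and is Lipschitz in $\theta$. By \eqref{DK}, the norm $|F^m_{jk}|_7$ and its Lipschitz constant in $\theta$ are at most $C^{m+1}|a_{jk}|^{-m-2}$. Its Lipschitz constant in $b$ is at most $C^{m+1}|a_{jk}|^{-m-3}$. Since $|a_{jk}|\ge d\ge d_0$, the sums over $m$ converge. Also $\sum_k|a_{jk}|^{-l}\le d^{-l}$ for $l\ge3$.

Because $\xi_k$ has zero mean,
\[
F^0_{jk}=M_kK(x_{jk}),\qquad F^1_{jk}=M_k\,DK(x_{jk})R_j\xi_j .
\]
The first term is constant in $y$ and the second has zero mean. So $\tau_j$ involves only $m\ge1$, and by \eqref{Newton},
\[
g_j=\sum_{k\ne j}M_k\bigl(K(a_{jk})-K(x_{jk})\bigr)-\sum_{k\ne j}\sum_{m\ge2}\bar F^m_{jk}.
\]
This proves \eqref{hyp} and \eqref{leading}. Continuity in $t$ follows from the locally uniform convergence in Assumption \ref{ass}. Finally, $(D\xi_j)^T\tau_j=(D\eta_j)^T(F_j-\bar F_j)$ is the pull-back by $\eta_j$ of a curl free field, so it is a gradient on $E_j$.
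\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
We have $d_0\ge d_0v^2\ge D_0$ and $\delta\le1/D_0$. For $D_0$ large, Lemmas \ref{lem:generic} and \ref{lem:tide} allow us to apply Proposition \ref{prop:main}. The maps \eqref{ansatz} are volume preserving embeddings, and their images are disjoint since $d_0$ is large. Define $p\circ\eta_j=\rho_jP_j$. We have $\ddot a_j+\ddot b_j=-\bar F_j$ and $R_j^T\dot R_j=\omega_jJ$. Hence
\[
R_j^T\Bigl(\partial_t^2\eta_j+\sum_k\rho_k\int_{E_k}K(\eta_j-\eta_k(y'))\,dy'\Bigr)=\cE_j ,
\]
where the sum includes $k=j$. Thus the first equation of \eqref{system} is the momentum equation in \eqref{EP}, multiplied by $(D\eta_j)^T$. The lower bound on $P_j$ gives $p>0$ and the Taylor sign condition. The estimates follow from $\|U\|_*\le\Lambda$ and $\|f\|_{C^m}\lesssim_m|f|_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
There is $c>0$ such that $|a_{jk}(t)|\ge ct$ for large $t$. Put $v=\min(1,cN^{-1/3})$ and $d_0=vT$. For $T$ large, the orbit $a_j(T+\cdot)$ satisfies Assumption \ref{ass} and $d_0v^2=v^3T\ge D_0$. Apply Theorem \ref{thm:quant} with the orientations $R_j(T)$.
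\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
Write the supremum in the statement as $\mu^{-2}$, so that $|w_j-w_k|\ge\mu$. Set $a_j=(t+T)w_j+c_j$ with $c_j(0)=\dot c_j(0)=0$. In the region $\sup_j|c_j|<\mu(t+T)/4$ we have $|a_{jk}|\ge\frac12(t+T)|w_j-w_k|$. There \eqref{Newton} is a Lipschitz differential equation for $(c_j)$ in $\ell^\infty$, and $|\ddot c_j|\le C(t+T)^{-2}$. Hence $|\dot c_j|\le C/T$, and for large $T$ the solution never leaves the region. It satisfies
\[
\sum_{k\ne j}|a_{jk}|^{-3}\le8\mu^{-3}(t+T)^{-3}.
\]
So Assumption \ref{ass} holds with $v=\min(1,\mu/2)$ and $d_0=vT$, and $d_0v^2\ge D_0$ for large $T$.
\end{proof}

\section{Jacobi ellipsoids}\label{sec:jac}

Let $E$ be a secularly stable Jacobi ellipsoid. Put $r=Jy\in\cS_1$ and $r_*=\HH r$. Since $\alpha_1\neq\alpha_2$, the field $r$ is not tangent to $\partial E$, so $r_*\ne0$. The function $W_\theta$ does not change when $\xi$ is rotated about the third axis, so $\cL r=0$. Hence the hyperplane
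\[
\mathcal V=\{(\zeta,z)\in\cS_1\times\cH_1:\ \ip zr=0\}
\]
is invariant under $\cA_1$. We shall use the linear flow only on $\mathcal V$. The remaining component of $z$ will be determined by the balance of angular momentum.

\begin{lemma}\label{lem:J}
For $n\ge2$, the operator $\cL$ is positive definite on $\cH_n$. The group $e^{t\cA_1}$, $t\in\R$, is bounded on $\mathcal V$.
\end{lemma}

\begin{proof}
For $\zeta\in\cS_n$ with $n\ge1$, the function $h=\zeta\cdot\nu$ is admissible, and $\int_{\partial E}|y_\perp|^2h\,dS=2\ip\zeta{y_\perp}$. So the left side of \eqref{secular} equals
\[
\widetilde\cQ(\zeta)=\ip{\cL\zeta}{\zeta}+4\omega^2\|r\|^{-2}\ip\zeta{y_\perp}^2 .
\]
This form is nonnegative and vanishes exactly when $\HH\zeta\in\R r_*$. For $n\ge2$ we have $\ip\zeta{y_\perp}=0$, and the first claim follows.

Let $(\zeta,z)$ be a trajectory of $\cA_1$ in $\mathcal V$. Then $z=\zeta_t+\cC\zeta$, so $\ip{\zeta_t}r=-2\omega\ip\zeta{y_\perp}$. Let $\zeta_t'$ be the part of $\zeta_t$ orthogonal to $r$. The conserved energy is
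\[
\mathsf E=\|\zeta_t\|^2+\ip{\cL\zeta}\zeta=\|\zeta_t'\|^2+\widetilde\cQ(\zeta).
\]
The linear form $\ip\zeta{y_\perp}$ depends only on $\zeta\cdot\nu$ and vanishes at $r$. It therefore vanishes on the null space of $\widetilde\cQ$, and we get $\|\zeta_t\|^2\lesssim\mathsf E$. Thus $\zeta_t$ is bounded on $\R$ for every trajectory in $\mathcal V$.

In view of the Jordan form, it remains to exclude trajectories with $\zeta=\zeta_0+t\zeta_1$ and $\zeta_1\ne0$. For such a trajectory $\widetilde\cQ(\zeta)\le\mathsf E$ forces $\widetilde\cQ(\zeta_1)=0$. So $\HH\zeta_1\in\R r_*$, and $\ip z{\zeta_1}=0$. At $t=0$ we have $z=\zeta_1+\cC\zeta_0$ and $\cC\zeta_1=z_t=-\cL\zeta_0$. Hence
\[
0=\|\zeta_1\|^2+\ip{\cC\zeta_0}{\zeta_1}=\|\zeta_1\|^2+\ip{\cL\zeta_0}{\zeta_0}=\mathsf E ,
\]
and $\zeta_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:J}]
Shift time by $T$ as in the proof of Theorem \ref{thm:N}. In this proof the constants may depend on the orbit, and so on $v$, but not on $T$. We modify the map $\Gamma$ only in the block $n=1$ of each Jacobi ellipsoid. By Lemmas \ref{lem:L} and \ref{lem:J}, the proof of Lemma \ref{lem:lin} applies to all other blocks. Define
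\begin{gather*}
\gamma(t,U)=\ip{\tau(t,U)}{J\xi},\qquad \mathfrak m=\ip{\theta_t+\omega J\theta}{J\theta},\\
\ell=\ip Yr-\mathfrak m+\int_t^\infty\gamma(s,U(s))\,ds .
\end{gather*}

We first estimate $\ell$. By \eqref{leading},
\[
\gamma(t,0)=(R^T\mathcal TR)_{12}\int_E(y_1^2-y_2^2)\,dy+O(d^{-4}).
\]
The entry $(R^T\mathcal TR)_{12}$ is a combination of $\cos2\omega t$ and $\sin2\omega t$ with coefficients linear in $\mathcal T$. Since $\ddot a_j=O(d^{-2})$, the velocities are bounded. So $\mathcal T=O(d^{-3})$ and $\dot{\mathcal T}=O(d^{-4})$. An integration by parts gives $|\ell|+|\dot\ell|\lesssim d^{-3}$ at $U=0$. By \eqref{hyp}, $|\Delta\gamma|\le C_\Lambda d^{-3}\eps\|U-U'\|_*$. As $Y$ and $\mathfrak m$ are quadratic, \eqref{weights} yields
\begin{equation}\label{ell}
|\Delta\ell|+|\Delta\dot\ell|\le C_\Lambda\eps^2\|U-U'\|_*\le C_\Lambda\delta\,d^{-3}\|U-U'\|_* .
\end{equation}

In the block $n=1$, let $f'$ be the part of $f_0+f_2$ orthogonal to $r_*$. In place of \eqref{first} we solve
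\[
\partial_t(\zeta,z')=\cA_1(\zeta,z')+\bigl(f_1+\ell\,\|r_*\|^{-2}r_*,\ f'\bigr)\qquad\text{in }\mathcal V,
\]
integrating from $+\infty$. By Lemma \ref{lem:J} and the bounds on $\ell$, the estimates of Step 2 in the proof of Proposition \ref{prop:main} are unchanged. For $T$ large we get a fixed point $U$.

Now \eqref{second} holds up to a multiple of $r_*$. So $\det D\xi=1$, $\ddot b=g$, and \eqref{multiplier} becomes
\begin{equation}\label{multiplier2}
(D\xi)^T\cE+\nabla P=\lambda(t)+\mu(t)\,r_* .
\end{equation}
By construction $\ip{\zeta_t+\cC\zeta-f_1}{r}=\ell$. By \eqref{sources}, $\zeta_t+\cC\zeta-f_1=\PP_*(\theta_t+2\omega J\theta+Y)$. Therefore
\[
\ip{\theta_t+2\omega J\theta}{r}+\mathfrak m=\int_t^\infty\gamma\,ds .
\]
Differentiating, we find $\ip{\theta_{tt}+2\omega J\theta_t+\tau}{J\xi}=0$. We also have $\xi_\perp\cdot J\xi=0$, and $\ip{G(\theta)}{J\xi}=0$ because $K$ is odd and $K(x)\cdot Jx=0$. Thus $\cE$ is orthogonal to $J\xi$, as well as to the constants. By \eqref{pressure} and \eqref{multiplier2}, so is $(D\xi)^{-T}(\lambda+\mu r_*)$. These are four linear equations for $(\lambda,\mu)$. At $\theta=0$ they read $|E|\lambda=0$ and $\|r_*\|^2\mu=0$. Since $\theta$ is small, $\lambda=0$ and $\mu=0$.

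So $U$ solves \eqref{system}, and we conclude as in the proofs of Proposition \ref{prop:main} and Theorem \ref{thm:quant}.
\end{proof}

\section{Tidal precession}\label{sec:prec}

\begin{proof}[Proof of Proposition \ref{prop:prec}]
We drop the index $j$. We have $S=\rho\int_ER\xi\times\partial_t(R\xi)\,dy$. With $S^\infty=\frac M5(\alpha_1^2+\alpha_2^2)\omega\bn$, this gives
\begin{equation}\label{Sdiff}
|S(t)-S^\infty|\lesssim\|\theta\|_\infty+\|\theta_t\|_\infty .
\end{equation}
The pressure exerts no torque, by \eqref{pressure}, and neither does the self-attraction. By \eqref{rate} and Lemma \ref{lem:tide},
\[
\dot S=-\rho\int_ER\xi\times(F-\bar F)\,dy=-\rho\int_ERy\times\mathcal TRy\,dy+O(t^{-4}).
\]
The matrix of second moments is
\[
\rho\int_ERy\otimes Ry\,dy=\frac M{10}(\alpha_1^2+\alpha_2^2)\,I-\beta\,\bn\otimes\bn+Z(t).
\]
Here $Z=0$ for a spheroid. For a Jacobi ellipsoid, $Z$ is a combination of $\cos2\omega t$ and $\sin2\omega t$ with constant coefficients. The multiple of $I$ does not contribute to $\dot S$, since $\mathcal T$ is symmetric. After an integration by parts, $Z$ contributes $O(t^{-3})$ to $\int_t^\infty\dot S\,ds$. The remaining part of $\dot S$ is
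\[
\beta\,\bn\times\mathcal T\bn=-3\beta\sum_{k\ne j}M_k\frac{(\bn\cdot a_{jk})\,\bn\times a_{jk}}{|a_{jk}|^5}.
\]
We insert $a_{jk}=tw_{jk}+o(t)$ and integrate from $t$ to $+\infty$. This gives the expansion. The optimality of \eqref{rate} then follows from \eqref{Sdiff}.
\end{proof}

\end{document}
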